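\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cigar}{\mathrm{Cigar}}

\begin{document}
\title{Symmetry of 3D ancient Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete simply connected 3D ancient Ricci flow with bounded curvature has a circle symmetry, and that it is $O(2)$-symmetric if it is non-compact. The flow may be collapsed and need not be a soliton. We also show that a collapsed flow with positive curvature either collapses with bounded curvature and diameter at the parabolic scale along a sequence of times, or converges backwards in time, without rescaling, to a flat $\R^2\times S^1$ or $\R\times T^2$.
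\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}
In this paper an \emph{ancient flow} is a complete connected Ricci flow $(M,g(t))$, $t\in(-\infty,0]$, whose curvature is bounded on compact time intervals. It is \emph{collapsed} if there is no $\kappa>0$ for which it is $\kappa$-noncollapsed at all scales.

In dimension 2, the simply connected ancient flows are the plane, the shrinking sphere, the cigar and the sausage \cite{Chu,DHS,DS}. Each has a circle symmetry.

In dimension 3, the non-collapsed flows were classified by Brendle \cite{Br1,Br2} and Brendle--Daskalopoulos--\v{S}e\v{s}um \cite{BDS}, see also \cite{BK}. The simply connected ones with positive curvature are the shrinking sphere, Perelman's solution and the Bryant soliton, and these are rotationally symmetric. Collapsed flows are more varied. They include the solutions of Fateev \cite{Fat} and Bakas--Kong--Ni \cite{BKN}, Lai's flying wings \cite{Lai1}, and the pancake of Bourni--Buttsworth--Lafuente--Langford \cite{BBLL}.

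Lai \cite{Lai2} proved that all 3D steady gradient solitons are $O(2)$-symmetric, and pointed to this as the symmetry shared by the known ancient flows. This raises the question whether every 3D ancient flow has a continuous symmetry. Our main theorem answers it.

\begin{theorem}[Symmetry theorem]\label{t:main}
Let $(M,g(t))$ be a simply connected 3D ancient flow. Then there is an effective circle action on $M$ which is isometric for every $g(t)$. If $M$ is non-compact, then the flow is $O(2)$-symmetric.
\end{theorem}

Here \emph{$O(2)$-symmetric} means that $O(2)$ acts effectively and isometrically, and that $g(t)$ is a warped product with $S^1$-fibers away from the fixed set of $SO(2)$. The ancient Berger spheres show that this can fail when $M$ is compact. Theorem \ref{t:main} contains Lai's theorem for solitons with positive curvature, and the proof does not use her theorem.

The first step is to describe collapsed flows as $t\to-\infty$. Let
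\[
\Omega=\Big\{x\in M:\int_{-\infty}^0R(x,t)\,dt<\infty\Big\}.
\]

\begin{theorem}[Backward limits]\label{t:limits}
Let $(M,g(t))$ be a simply connected 3D ancient flow with positive curvature. Then exactly one of the following holds.
\begin{enumerate}
\item The flow is non-collapsed.
\item $M=S^3$, and for some $T_i\to\infty$ the metrics $T_i^{-1}g(-T_i)$ have uniformly bounded curvature and diameter, and volume tending to zero.
\item $\Omega$ is a non-empty open set, on which $g(t)$ converges smoothly as $t\to-\infty$ to a complete flat product $\R^2\times S^1$.
\item The same holds with a complete flat product $\R\times T^2$.
\end{enumerate}
\end{theorem}

In particular, a non-compact flow with positive curvature is either the Bryant soliton or comes out of a flat $\R^2\times S^1$ of a definite size. This is an analogue of X.-J. Wang's theorem that a convex ancient mean curvature flow either sweeps out the whole space or stays in a slab \cite{Wang}.

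Next we show that the flow inherits the compact translations of its backward limit.

\begin{theorem}\label{t:inherit}
In case (3) of Theorem \ref{t:limits}, the rotations of the $S^1$-factor extend to isometries of the flow, and the flow is $O(2)$-symmetric. In case (4), $M=S^3$ and the translations of the $T^2$-factor extend to an isometric $T^2$-action.
\end{theorem}

We do not classify the collapsed flows. The theorems reduce that problem to flows with at most two space variables.

\subsection{Outline of difficulties and proofs}
As in \cite{Br2,Lai2}, we evolve an approximate Killing field by a heat equation, so that its Lie derivative solves the linearized Ricci--DeTurck flow. From \cite{Lai2} we also take the idea of combining the Anderson--Chow estimate \cite{AC} with the positivity of $R^2-2|\Ric|^2$.

There are two new difficulties. First, there is no potential function with which to organize the geometry, and the number of collapsed directions may change with time. Second, a pointed limit along times $t_i\to-\infty$ can have positive curvature, and then nothing is known about its symmetry. So we cannot start from a metric that is almost symmetric everywhere.

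\textbf{Section \ref{s:pre}} collects standard results and a heat kernel estimate.

\textbf{Section \ref{s:asymp}} proves Theorem \ref{t:limits}. We study collapsed limits, as Chow--Glickenstein--Lu \cite{CGL} did, and apply Perelman's curvature estimate on covering spaces, as in \cite{Bam,Lai2}. The main new points are a configuration of two short loops that persists backwards in time, and the convergence of the Levi-Civita connections before the metrics are known to converge.

\textbf{Section \ref{s:approx}} turns a family of short loops into a vector field that is Killing to any prescribed polynomial order.

\textbf{Section \ref{s:lie}} proves a Liouville theorem for the linearized flow. It needs only polynomial decay in the almost flat region, where \cite{Lai2} uses exponential decay. It needs no smallness where the curvature is uniformly positive, which resolves the second difficulty.

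\textbf{Section \ref{s:killing}} constructs the Killing fields, and \textbf{Section \ref{s:O2}} proves the $O(2)$-symmetry.

\section{Preliminaries}\label{s:pre}

The letters $c,C$ denote positive constants that may change from line to line. We pass to subsequences without comment. We write $\Box=\partial_t-\Delta$.

\subsection{Ancient flows and the curvature scale}
A 3D ancient flow has non-negative sectional curvature \cite{Chen}. So $0\le\Ric\le\frac12Rg$. If $\lambda_1,\lambda_2,\lambda_3$ are the principal sectional curvatures, then
\[
S:=R^2-2|\Ric|^2=4(\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3)\ge0,
\]
and $S$ vanishes exactly where $\Ric$ has a kernel. By Hamilton's strong maximum principle, either the curvature is positive or the universal cover splits off a line. In the second case Theorem \ref{t:main} follows from the 2D classification. That classification also shows that a non-flat eternal flow with bounded curvature either has positive curvature or is covered by $\R\times\cigar$.

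\emph{From now on $M$ is simply connected and the curvature is positive.} So $M$ is $S^3$ or $\R^3$. Hamilton's Harnack inequality \cite{Ham} gives $\partial_tR\ge0$ and
\begin{equation}\label{e:harnack}
R(y,s)\le R(x,t)\exp\frac{d_s^2(x,y)}{2(t-s)},\qquad s<t.
\end{equation}
We rescale so that $R\le1$. The \emph{curvature scale} is
\[
\rho(x,t)=\sup\{r:R(\cdot,t)\le r^{-2}\text{ on }B_t(x,r)\}\ge1.
\]
It is continuous, $1$-Lipschitz in $x$ and non-increasing in $t$. Shi's estimates and \cite[Lemma 8.3]{Per} give
\begin{equation}\label{e:shi}
|\nabla^m\Rm|\le C_m\rho^{-2-m},\qquad 0\le-\partial_td_t(x,y)\le\frac{C}{\min\{\rho(x,t),\rho(y,t)\}}.
\end{equation}
We use \cite[Corollary 11.6]{Per} in the following form.

\begin{lem}[Perelman's curvature estimate]\label{l:perelman}
Suppose $W\subset M$ is open and $B_t(x,r)\Subset W$. If the $r$-ball about a lift of $x$ in some covering of $W$ has volume at least $\kappa r^3$, then $\rho(x,t)\ge c(\kappa)r$.
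\end{lem}

\subsection{Reduced distance and heat kernel estimates}
Let $l(y,\tau)$ be the reduced distance from $(x,t)$ to $(y,t-\tau)$. By \cite[\S7]{Per} and \cite[\S2 and Lemma 3.2]{Ye} we have $\min l(\cdot,\tau)\le\frac32$, the weak inequality $(\partial_\tau+\Delta)(4\tau l)\le6$, and
\begin{equation}\label{e:l}
|\nabla l|^2+R\le\frac{3l}{\tau},\qquad|\partial_\tau l|\le\frac{Cl}{\tau},\qquad d^2_{t-\tau}(y,z)\le C\tau\big(1+l(y,\tau)+l(z,\tau)\big).
\end{equation}
None of these requires non-collapsing. The first shows that $\sqrt l$ is $\tau^{-1/2}$-Lipschitz, and hence
\begin{equation}\label{e:rhol}
\rho^{-2}(y,t-\tau)\le C\tau^{-1}(1+l(y,\tau)).
\end{equation}
Let $\nu_{x,t;s}$ be the conjugate heat kernel measure at time $s$ based at $(x,t)$.

\begin{lem}\label{l:heat}
On any non-flat 3D ancient flow with $R\le1$, the measure $\nu=\nu_{x,t;t-\tau}$ satisfies
\[
\int e^{l/4}d\nu\le4,\qquad\int e^{d_{t-\tau}(x,\cdot)}d\nu\le Ce^{C\tau},\qquad\int\rho^{-k}d\nu\le C_k(\rho(x,t)+\tau)^{-k/2}.
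\]
\end{lem}

\begin{proof}
Let $L=4\tau l$ and $m_k=\int L^kd\nu$. Since $|\nabla L|^2\le12L$, we have $m_k'\le12k^2m_{k-1}$. So $m_k\le(12\tau)^kk!$, and summing gives the first estimate. The second follows from $\Box d\ge-C$ on $\{d\ge1\}$, see \cite[Lemma 8.3]{Per}.

By \eqref{e:rhol} and the first estimate, $\int\rho^{-k}d\nu\le C_k\tau^{-k/2}$. This proves the third estimate when $\tau\ge c\rho(x,t)$. When $\tau\le c\rho(x,t)$ and $c$ is small, the second estimate bounds the mass outside $B_{t-\tau}(x,\frac12\rho(x,t))$ by $Ce^{-\rho(x,t)/4}$. Inside this ball $\rho\ge\frac12\rho(x,t)$, so the third estimate follows again.
\end{proof}

For a bounded function $U$, let $P^U_{s,t}$ be the solution operator of $\Box u=Uu$ from time $s$ to time $t$. The Feynman--Kac formula says
\[
P^U_{-T,0}f(p)=\mathbb E\Big[\exp\Big(\int_{-T}^0U(\mathbf x_s,s)\,ds\Big)f(\mathbf x_{-T})\Big],
\]
where $\mathbf x_s$ is the backward Brownian motion from $(p,0)$, with law $\nu_{p,0;s}$. The kernel $w(\cdot,s)$ of $P^U_{s,0}$ at $p$ solves the adjoint equation
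\begin{equation}\label{e:adjoint}
-\partial_sw=\Delta w+(U-R)w.
\end{equation}
By Lemma \ref{l:heat}, the mass of $w(\cdot,-T)$ outside $B_{-T}(p,CT)$ is bounded if $C$ is large. So volume comparison gives
\begin{equation}\label{e:mass}
P^U_{-T,0}1(p)\le C+CT^3\sup w(\cdot,-T),\qquad T\ge1.
\end{equation}

\subsection{Essential loops}
A loop based at $x$ is \emph{short} at time $t$ if its length is at most $\rho(x,t)/100$. It then lifts under $\exp_x$ to a curve starting at $0\in T_xM$. We call a short loop \emph{essential} if this lift is not closed.

The endpoint of the lift varies continuously in the discrete set $\exp_x^{-1}(x)$. So being essential is preserved when the loop, its base point and the time vary continuously, as long as the loop stays short. An inessential short loop contracts radially through loops of at most twice its length. Hence, for sufficiently short loops, the notion is the same for two bi-Lipschitz metrics with bounded curvature.

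A short non-constant geodesic loop is essential. An essential loop cannot lift to a closed loop in a covering whose injectivity radius there exceeds its length.

\begin{lem}\label{l:inj}
There is $\iota>0$ such that $\operatorname{inj}g(t)\ge\iota$ for all $t\le0$.
\end{lem}

\begin{proof}
The injectivity radius of $g(0)$ is positive. For non-compact $M$ this is the Gromoll--Meyer estimate for bounded positive curvature \cite{GM}. A geodesic loop of length at most $1/100$ at time $t$ stays short, hence essential, up to time $0$. Its length does not increase, so it is at least $2\operatorname{inj}g(0)$.
\end{proof}

\begin{lem}\label{l:orbit}
There is $c>0$ with the following property. Let $X\not\equiv0$ be a Killing field whose time-one map is the identity. Suppose $|\Rm|\le r^{-2}$ on $B(x,r)$ and $r^{-1}|X|+|\nabla X|\le c$ at $x$. Then the orbit of $x$ over unit time is an essential loop.
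\end{lem}

\begin{proof}
At a zero of $X$, the endomorphism $\nabla X\ne0$ generates a rotation of period one, so $|\nabla X|\ge2\pi$. Thus $X(x)\ne0$. The orbit has length at most $cr$ and total geodesic curvature at most $c$, so its lift is not closed.
\end{proof}

\subsection{Collapsing with bounded curvature}
Let $(M,g_i,x_i)$ be complete, with curvature and all its derivatives bounded on each $B(x_i,A)$ independently of $i$. Suppose they converge to a space $Y$ of dimension less than $3$. We use three known facts.

\smallskip\noindent
\textbf{(C1)} \cite{Fuk,CFG}, see also \cite{CGL}. Over any compact part of $Y$ and for large $i$, the Gromov--Hausdorff approximations can be chosen as follows. If $\dim Y=2$, then $Y$ is an orbifold with only cone points and the map is a Seifert fibration. If $\dim Y=1$, then $Y$ is a line, a ray or a segment, the map is a $T^2$-bundle over the interior, and a neighborhood of an endpoint has a solid torus as preimage. The preimage of a fixed small ball has a universal cover that is uniformly non-collapsed over the center of the ball. The remaining cases of the general theory (Klein bottle fibers, or $Y$ a point or a circle) do not occur, because $M$ is $S^3$ or $\R^3$.

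\smallskip\noindent
\textbf{(C2)} \cite{CFG}, see \cite[\S1]{PRT}. Suppose $Y$ is compact, so that $M=S^3$, and let $n=3-\dim Y$. For $\epsilon>0$ and large $i$ there are an effective $T^n$-action and an invariant metric $g_i'$ with $e^{-\epsilon}g_i\le g_i'\le e^\epsilon g_i$, such that $M/T^n$ is $\epsilon$-close to $Y$. The curvature of $g_i'$ is bounded independently of $i$ and $\epsilon$, and its derivatives are bounded independently of $i$.

\smallskip\noindent
\textbf{(C3)} (Burago--Toponogov \cite{BT}). A closed simply connected 3-manifold with $\sec\le1$ and $\Ric\ge a>0$ has injectivity radius at least $c(a)>0$.

\section{Asymptotic geometry at time $-\infty$}\label{s:asymp}

In this section we prove Theorem \ref{t:limits}.

\subsection{Classification of collapsed limits}
Consider rescalings $g_i(t)=r_i^{-2}g(t_i+r_i^2t)$, $t\le0$, with base points $x_i$. We call them a \emph{collapsing sequence} if $\vol B_{-1}(x_i,1)\to0$ and, for all $t<0$ and $A>0$, the curvature on $B_t(x_i,A)$ is bounded independently of $i$.

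By \eqref{e:harnack}, the curvature condition holds if $R_{g_i}(x_i,0)$ is bounded. Given that condition, the volume condition is equivalent to the existence of essential loops near $x_i$ with lengths tending to zero. Let $Y$ be the limit of $(M,g_i(-1),x_i)$. We call the sequence \emph{flat} if the curvature on each $B_t(x_i,A)$, $t<0$, tends to zero.

\begin{lem}\label{l:limits}
A collapsing sequence has the following properties.
\begin{enumerate}
\item If $Y$ is not a line, there are open solid tori $H_i$ with connected complements and $B_{-1}(x_i,2c)\subset H_i\subset B_{-1}(x_i,C)$. Every essential loop of length at most $c$ based in $B_{-1}(x_i,c)$ is non-trivial in $\pi_1(H_i)=\Z$.
\item If $Y$ is non-compact, there are domains $\mathcal U_i\supset B_{-1}(x_i,A_i)$, $A_i\to\infty$, whose universal covers converge smoothly for $t<0$ to a flat flow or to $\R\times\cigar$.
\end{enumerate}
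In the last case we say the sequence has \emph{cigar type}. Then there is $z\in Y$ such that $d(z,\cdot)$ lifts to the distance from the axis of $\R\times\cigar$, and the spheres about $z$ have uniformly bounded diameter.
\end{lem}

\begin{proof}
(1) If $\dim Y=2$, let $H_i$ be the preimage of a small disk about $\lim x_i$. If $\dim Y=1$, let it be the preimage of a half-open interval containing $\lim x_i$ and exactly one endpoint of $Y$. By (C1) and volume comparison, the universal cover of $H_i$ is uniformly non-collapsed near the lifts of $x_i$. This proves (1).

(2) Take the preimage of a large compact connected piece of $Y$. If $\dim Y=2$, it is a Seifert manifold with boundary, so the fiber has infinite order. In all cases the preimage of a small ball, centered at the endpoint if $Y$ is a ray, is therefore $\pi_1$-injective. By (C1) and a diagonal argument, the universal covers converge to a complete flow $N$ with non-negative curvature. The deck groups converge to a group $G$ of isometries with $N/G=Y$.

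The deck groups contain elements of infinite order that move the base point arbitrarily little. So $G$ is non-compact, and each time-slice of $N$ is a product $\R\times\Sigma$ by \cite[\S6]{CG}.

The Gauss curvature $K$ of $\Sigma$ is bounded. Otherwise point-picking gives $q_j\to\infty$ with $K(q_j)\to\infty$ and $\rho(q_j)^{-2}\le CK(q_j)$. Unit balls in $\Sigma$ have area bounded below \cite{CK}. So \eqref{e:shi} gives $\int_{B(q_j,1)}K\ge c$ for all $j$, contradicting the Cohn-Vossen inequality.

If $N$ is not flat, then $\Sigma$ is non-compact because $Y$ is. So $N=\R\times\cigar$ by the 2D classification. The short elements of infinite order show that $G$ is transitive on the axis. Let $z$ be the image of the axis. Each sphere about $z$ is the image of one circle of the cigar, so it has bounded diameter.
\end{proof}

\subsection{A configuration that persists backwards in time}
The following definition models a small flat torus with a short loop that dies on each of its sides.

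\begin{defn}
A triple $(x,t,r)$ with $t+r^2\le0$ is \emph{$\epsilon$-toric} if $R(x,t+r^2)\le r^{-2}$ and the following holds at time $t$. There is an open cover $M=W_1\cup W_2$ with $W_1\cap W_2\subset B_t(x,\epsilon r)$, and there are essential loops $\sigma_1,\sigma_2\subset W_1\cap W_2$ of length at most $\epsilon r$ such that $\sigma_j$ is contractible in $W_j$.
\end{defn}

\begin{lem}\label{l:toric}
There is $\epsilon_0>0$ such that if $(x,t,r)$ is $\epsilon_0$-toric, then $|s|R(x,s)\to0$ as $s\to-\infty$. Moreover, $(M,|s|^{-1}g(s),x)$ converges to a line along a sequence $s\to-\infty$.
\end{lem}

\begin{proof}
A sequence of $\epsilon_i$-toric triples $(x_i,t_i,r_i)$ with $\epsilon_i\to0$ gives a collapsing sequence, in which $t_i$ becomes time $-1$. Suppose $Y$ is not a line, and take $H_i$ from Lemma \ref{l:limits}. The connected set $M\setminus H_i$ misses $W_1\cap W_2$, so it misses one of the $W_j$. Then $W_j\subset H_i$, and $\sigma_j$ is contractible in $H_i$, a contradiction. So $Y$ is a line, and the sequence is flat by Lemma \ref{l:limits}.

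It follows that for all small $\epsilon$, if $(x,t,r)$ is $\epsilon$-toric then $(x,t-4r^2,2r)$ is $\frac34\epsilon$-toric, with the same sets and loops. Iterating gives $\epsilon_j$-toric triples $(x,t_j,2^jr)$ with $\epsilon_j\to0$ and $|t_j|$ comparable to $4^j$. The lemma follows from the first paragraph and $\partial_tR\ge0$.
\end{proof}

\subsection{Blow-down limits}

\begin{prop}\label{p:dichotomy}
If the flow is collapsed, then one of the following holds.
\begin{enumerate}
\item[(A)] There is $x_0\in M$ with $|t|R(x_0,t)\to0$ as $t\to-\infty$.
\item[(B)] $M=S^3$, and there are $\delta>0$ and $T_i\to\infty$ such that $T_i^{-1}g(-T_i)$ has uniformly bounded curvature and diameter, and volume at most $T_i^{-\delta}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a base point $(p,0)$ and choose $p_\tau$ with $l(p_\tau,\tau)\le\frac32$. By \eqref{e:l} and volume comparison, the reduced volume $\mathcal V(\tau)$ is comparable, up to universal constants, to
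\[
v(\tau)=\tau^{-3/2}\vol B_{-\tau}(p_\tau,\sqrt\tau).
\]

We claim $\mathcal V(\tau)\to0$. Let $l'$ be the reduced distance from another point $(x,t)$, $t<0$. Integrate the inequalities for $4\tau l$ and $4\tau l'$ against $\nu_{x,t;s}$. For all $s\ll0$ we find a point at time $s$ where $l+l'\le4$. So the limits of the two reduced volumes are comparable. If they were positive, the flow would be non-collapsed by \cite[\S7.3]{Per}.

So for any $T_i\to\infty$, the \emph{blow-down sequence} $g_i(t)=T_i^{-1}g(T_it)$, $x_i=p_{T_i}$, is a collapsing sequence by \eqref{e:l}.

\smallskip\noindent
\textbf{Step 1: If a blow-down sequence has cigar type, then (A) holds.}
Choose $z_i\to z$ and let $r=d_{g_i(-1)}(z_i,\cdot)$.

First we show that $M$ is compact. Otherwise let $o_i$ be a soul point of $g_i(-1)$. The function $d(o_i,\cdot)$ has no critical point other than $o_i$ \cite{Pet}. So it has no local maximum, and balls about $o_i$ are contractible. If $r(o_i)$ is bounded, the essential loops at $z_i$ with length tending to zero are contractible in $\mathcal U_i$, which is impossible. If $r(o_i)\to\infty$, take $A$ much larger than the diameters of the spheres about $z$. Then $d(o_i,\cdot)<d(o_i,z_i)$ on $\{r=A\}$, which produces a local maximum. So $M$ is compact.

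Let
\[
W_1=\{r<4\},\qquad W_2=\{r>1\},\qquad\mathcal N=\{2\le r\le3\}.
\]
We claim that there are $g_i(-1)$-geodesic loops $\sigma_2$ based in $\mathcal N$, with length tending to zero, that are contractible in $W_2$. If not, then the universal cover of $W_2$ is uniformly non-collapsed over $\mathcal N$ at time $-1$. The same is true of the universal cover of $\mathcal U_i$.

The cigar flow extends smoothly to $t=0$. So there is $a>0$ such that, for each fixed $\eta\in(0,1)$ and large $i$, we have $g_i(-\eta)\ge2a\,g_i(-1)$ on $\mathcal N$. Let $s_i\le0$ be the last time at which $g_i(s_i)\ge a\,g_i(-1)$ on $\mathcal N$. For $t\in[-1,s_i]$, the sets $\{r\le2\}$ and $\{r\ge3\}$ are at distance at least $\sqrt a$. So for $y\in\mathcal N$, the ball $B_t(y,\sqrt a/3)$ is relatively compact in $W_1\subset\mathcal U_i$ or in $W_2$. Its lift to the corresponding cover has volume bounded below, because the part lying over $\mathcal N$ does.

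Lemma \ref{l:perelman} now gives $R\le C$ on $\mathcal N\times[-1,s_i]$, with $C$ independent of $\eta$. For small $\eta$ this forces $s_i=0$. Thus $\min_MR_g(\cdot,0)\le C/T_i\to0$, which is impossible on a compact manifold. This proves the claim.

Let $\sigma_1$ be the image of a circle of radius $2$ about the tip of the cigar. It is contractible in $W_1$. On a compact subset of $\R\times\cigar$ that misses the axis, the metrics stay uniformly equivalent as $t\to-\infty$, while $R\le Ce^{-c|t|}$ and $\rho\ge c|t|$. Fix a large $\lambda$ and $x\in\mathcal N$. For large $i$, both loops are essential at time $-\lambda$, and $(x,-\lambda,\sqrt{\lambda/2})$ is $C\lambda^{-1/2}$-toric for $g_i$. So Lemma \ref{l:toric} gives (A).

\smallskip\noindent
\textbf{Step 2: If all blow-down sequences are flat, then (A) holds.}
Let $T_j=4^jT_0$, $x_0=p_{T_0}$ and $a_j=T_j^{-1/2}d_{-T_j}(x_0,p_{T_j})$. By \eqref{e:l},
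\[
d_{-T_{j+1}}(p_{T_j},p_{T_{j+1}})\le C_1T_{j+1}^{1/2}.
\]
If $T_0$ is large and $a_j\le4C_1$, flatness gives $a_{j+1}\le\frac34a_j+C_1\le4C_1$. So the $a_j$ are bounded and $T_jR(x_0,-T_j)\to0$. This gives (A).

\smallskip\noindent
\textbf{Step 3: If (A) fails, then (B) holds.}
By Steps 1 and 2, each blow-down sequence is flat or has compact $Y$, and the second case occurs. We claim that each of them satisfies
\begin{equation}\label{e:drop}
\limsup_{i\to\infty}\frac{v(\lambda T_i)}{v(T_i)}\le C\lambda^{-1/2},\qquad\lambda\ge1,
\end{equation}
where $C$ may depend on the sequence but not on $\lambda$.

Suppose $Y$ is non-compact, so the sequence is flat. Then $l(x_i,\lambda)\le2$ for large $i$, so $p_{\lambda T_i}$ lies within distance $C\sqrt\lambda$ of $x_i$. Let $n(a)$ count the lifts of $x_i$ within distance $a$ of a fixed lift in the universal cover of $\mathcal U_i$. The powers of a short loop give $n(a)\ge c\,a\,n(2)$ for $a\ge2$. Using Dirichlet domains,
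\[
n(a)\vol B_{-1}(x_i,a)\le Ca^3,\qquad n(2)\vol B_{-1}(x_i,1)\ge c.
\]
So $\vol B_{-1}(x_i,a)\le Ca^2\vol B_{-1}(x_i,1)$. Since the limit is static, this proves \eqref{e:drop}.

Suppose $Y$ is compact. By (C3), the smallest Ricci eigenvalue of $g_i(-1)$ tends to zero at some point. Pull back the flows by exponential maps along a finite chain of balls, and apply the strong maximum principle to the limits. This shows that $S\to0$ uniformly on $M\times[-\lambda,-1]$. Since
\[
\frac{d}{dt}\vol(M)=-\int R,\qquad\frac{d^2}{dt^2}\vol(M)=\int S,
\]
we get $\vol_{-\lambda}(M)\le C\lambda\vol_{-1}(M)$ for large $i$. This proves \eqref{e:drop} again.

Now there is $\lambda>1$ such that $\mathcal V(\lambda T)\le\frac12\mathcal V(T)$ for all large $T$. Otherwise $\mathcal V(iT_i)>\frac12\mathcal V(T_i)$ for some $T_i\to\infty$, which contradicts \eqref{e:drop} because $\mathcal V$ is monotone. So $v(T)$ decays like a power of $T$. Taking a sequence with compact $Y$, volume comparison gives (B).
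\end{proof}

\subsection{The flat backward limit}

\begin{theorem}\label{t:flat}
Suppose (A) holds, and write $\varrho=\varrho(t)=\rho(x_0,t)$. Then $\Omega$ is open. On $\Omega$, as $t\to-\infty$, the metrics $g(t)$ increase and converge smoothly to a complete flat metric $g_{-\infty}$. We have $(\Omega,g_{-\infty})=\R^3/\Lambda$, where $\Lambda$ is a group of translations of rank one or two. Moreover, there are $c,D>0$ such that
\begin{enumerate}
\item $\varrho(t)\ge c|t|$;
\item for $t\ll0$, the ball $\overline B_t(x_0,2\varrho)$ contains a point with $\rho\le D$;
\item if $\rho(x,t)\ge D$, then $x\in\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
During the proof we define $\Omega$ by the condition $|t|R(x,t)\to0$. The two definitions will agree at the end. The symbol $o(1)$ refers to $t\to-\infty$.

\smallskip\noindent
\textbf{Step 1: The connections converge.}
By \eqref{e:harnack},
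\begin{equation}\label{e:F1}
|t|\sup_{B_t(x_0,A\sqrt{|t|})}R\to0\quad\text{for every }A.
\end{equation}
So $\varrho^2/|t|\to\infty$. We also have, for fixed $c$ and $C$,
\begin{equation}\label{e:F2}
d_t(x_0,y)\le C\varrho\ \text{ and }\ \rho(y,t)\ge c\varrho\quad\Longrightarrow\quad\varrho^2R(y,t)=o(1).
\end{equation}
Indeed, suppose $R(y,t)\ge c\varrho^{-2}$. By \eqref{e:shi}, this bound and $d(x_0,y)\le C\varrho$ persist, with other constants, back to a time $t-c'\varrho^2$. This contradicts \eqref{e:F1} at that time.

Let $\mathcal B_t=B_t(x_0,\varrho/2)$ and $x\in\mathcal B_t$. A $g(t)$-minimizing geodesic from $x_0$ to $x$ has length less than $\varrho$ at time $t-\varrho^2$. By \eqref{e:F1}, at earlier times $s$ its length grows more slowly than $\sqrt{|s|}$, so it stays in $B_s(x_0,\sqrt{|s|})$. Together with \eqref{e:F2}, this gives for all $s\le t$
\[
\rho(x,s)^2\ge c(\varrho^2+t-s),\qquad R(x,s)\le o(1)(\varrho^2+t-s)^{-1}.
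\]
In particular $\mathcal B_t\subset\Omega$ for $t\ll0$. Conversely, if $x\in\Omega$, then \eqref{e:shi} gives $d_t(x_0,x)=o(\sqrt{|t|})$. So $\Omega$ is open and connected, and each compact subset lies in $\mathcal B_t$ for $t\ll0$.

By interpolation, $|\nabla\Ric|(x,s)\le o(1)(\varrho^2+t-s)^{-3/2}$. Also
\[
g(t)\le g(s)\le\big(1+(t-s)\varrho^{-2}\big)^{o(1)}g(t)\quad\text{at }x.
\]
Integrate the evolution equation of the Christoffel symbols, and likewise of their derivatives. The connections converge smoothly on $\Omega$ to a flat torsion-free connection $\nabla^\infty$, and
\begin{equation}\label{e:conn}
|\nabla^\infty g(t)|_{g(t)}\le o(1)\varrho^{-1}\quad\text{on }\mathcal B_t.
\end{equation}

\smallskip\noindent
\textbf{Step 2: The limit is Euclidean.}
Let $G_t$ be the inner product $g(t)$ on $T_{x_0}M$. Then $G_0\le G_t\le|t|^{o(1)}G_0$. So a fixed vector has length $o(\varrho)$, and by \eqref{e:conn} its $\nabla^\infty$-geodesic exists for unit time. Any point of $\Omega$ can serve as $x_0$. Hence $\nabla^\infty$ is complete, and $\Omega=\R^3/\Lambda$ for a group $\Lambda$ of affine maps.

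A fixed loop at $x_0$ in $\Omega$ has length $|t|^{o(1)}$. By \eqref{e:conn}, its $\nabla^\infty$-holonomy $P$ satisfies $|P^*G_t-G_t|_{G_0}\le|t|^{-1/2+o(1)}$. The space of holonomy-invariant symmetric forms is cut out by finitely many such $P$. So it contains a form $G'_t$ with $|G_t'-G_t|_{G_0}\to0$. This form extends to a complete flat metric $g'_t$ on $\Omega$ with connection $\nabla^\infty$, and
\begin{equation}\label{e:close}
g(t)=(1+o(1))g'_t\quad\text{on }\mathcal B_t.
\end{equation}
The manifold $\Omega$ is non-compact and orientable, and it contains no Klein bottle. By \cite[\S3.5]{Wolf}, $\Lambda$ is trivial, or is generated by a screw motion with angle $\theta\notin2\pi\Z$, or is a group of translations of rank one or two.

\smallskip\noindent
\textbf{Step 3: The first two cases do not occur.}
In the screw case, let $K\subset\Omega$ be the closed axis. Consider the infinite cyclic cover of $M\setminus K$ defined by the linking number with $K$. In $g'_t$-cylindrical coordinates $(r,\phi,z)$, the group $\pi_1(\Omega\setminus K)$ is generated by translations of $(\phi,z)$ by $(2\pi,0)$ and $(\theta,b_t)$. The first has linking number $\pm1$. So the kernel of the linking number is generated by a translation by $(\theta',b_t)$ with $\theta'\in\theta+2\pi\Z$. Since $\theta'\ne0$, \eqref{e:close} shows that the cover has injectivity radius at least $c\varrho$ at distance $\varrho/4$ from $x_0$. If $\Lambda$ is trivial, the same holds in $M$ itself, and we set $K=\emptyset$.

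Choose $y\in\overline B_t(x_0,\varrho)$ with $R(y,t)=\varrho^{-2}$. By \eqref{e:F2}, $d:=d_t(x_0,y)\ge\varrho/2$. The closed ball $\overline B_t(y,d-\varrho/8)$ misses $K$. It contains a ball of radius $\varrho/8$ centered at distance $\varrho/4$ from $x_0$. So Lemma \ref{l:perelman} gives $\rho(y,t)\ge c\varrho$, which contradicts \eqref{e:F2}.

\begin{claim}\label{c:planar}
Suppose $\Lambda$ has rank one, $t_i\to-\infty$, $d_{t_i}(x_0,y_i)\le3\varrho(t_i)$ and $L_i/\varrho(t_i)\to0$. Then $(M,L_i^{-2}g(t_i),y_i)$ cannot converge to a space in which the spheres about some point $z$ have uniformly bounded diameter.
\end{claim}

To see this, let $z_i\to z$. Consider a circle of radius $\varrho/10$ about $x_0$ in the $\R^2$-factor of $(\Omega,g'_{t_i})$. By continuity it has two antipodal points at equal distance from $z_i$. This distance is at most $4\varrho$, and the two points are at least $\varrho/10$ apart. By Toponogov's theorem, the sphere of radius $AL_i$ about $z_i$ has diameter at least $AL_i/40$ for large $i$. As $A$ is arbitrary, the claim follows.

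\smallskip\noindent
\textbf{Step 4: The curvature is large somewhere in $\overline B_t(x_0,2\varrho)$.}
Fix a basis $\{\gamma_j\}$ of $\Lambda$. In rank two we choose it as follows. The flat torus $\Sigma$ through $x_0$ divides $M$ into two sides $W_\pm$. By Mayer--Vietoris and Alexander duality,
\[
\Lambda=H_1(\Sigma)=H_1(W_+)\oplus H_1(W_-)=\Z\oplus\Z,
\]
and we take generators of the two summands. Let $\ell=\ell(t)=\max_j|\gamma_j|_{G_t}=|t|^{o(1)}$. We claim that
\begin{equation}\label{e:min}
\min_{\overline B_t(x_0,2\varrho)}\rho(\cdot,t)\le C\ell\quad\text{for }t\ll0.
\end{equation}

Suppose the ratio of the minimum to $\ell$ tends to infinity along a sequence of times. Let $y$ maximize $R\cdot(2\varrho-d_t(x_0,\cdot))^2$ on this ball, and let $L=R(y,t)^{-1/2}$. The maximum is at least $1$, so $L/2\le\rho(y,t)\le L\le2\varrho$. By \eqref{e:F2} and our assumption, $\ell\ll L\ll\varrho$. In particular $d_t(x_0,y)\ge\varrho/2$.

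Let $q$ be the point at distance $\varrho/4$ from $x_0$ on a minimizing geodesic to $y$. By \eqref{e:close}, each $\gamma_j$ is represented by an essential loop at $q$ of length at most $2\ell$. Apply the gradient flow $\Psi_s$ of the $1$-concave function $\frac12d_t^2(x_0,\cdot)$. The map $\Psi_s$ is $e^s$-Lipschitz \cite[\S2]{Ptr}. It moves $q$ along the geodesic, and reaches $y$ with $e^s\le8$. During this homotopy the loops have length at most $16\ell$, so they stay short, and they avoid $B_t(x_0,\varrho/8)$. We obtain essential loops $\sigma_j$ at $y$ of length $o(L)$.

Rescaling at $(y,t)$ by $L$ therefore gives a collapsing sequence. It is not flat by \eqref{e:shi}, and $Y$ is non-compact because $L\ll\varrho$. So it has cigar type. In rank one this contradicts Claim \ref{c:planar} at the times $t-L^2$. In rank two, let $W$ be the side of $\Sigma$ containing $y$. By Lemma \ref{l:limits}(1), $\sigma_1$ and $\sigma_2$ are non-zero multiples of the core of a solid torus in $W$. But one of them vanishes in $H_1(W)=\Z$ and the other does not. This contradiction proves \eqref{e:min}.

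\smallskip\noindent
\textbf{Step 5: Conclusion.}
Base the reduced distance at $(x_0,0)$. The constant path gives $l(x_0,|t|)\le C$, so $l\le C\varrho^2/|t|$ on $\overline B_t(x_0,2\varrho)$. By \eqref{e:rhol} and \eqref{e:min},
\[
\varrho(t)\ge c|t|/\ell(t)\ge|t|^{1-o(1)}.
\]
So the curvature and its derivatives are integrable in time on compact subsets of $\Omega$, and $g(t)$ converges smoothly. The limit is $\nabla^\infty$-parallel. As $R$ is monotone in $t$, the two definitions of $\Omega$ agree. Now $\ell$ is bounded, which gives (1) and (2).

If $\rho(x,t)\ge D$, then $\rho(x,s)\ge D$ for all $s\le t$. By \eqref{e:shi}, $d_s(x_0,x)\le C|s|/D$ for $s\ll0$. For large $D$, (1) then gives $x\in\mathcal B_s\subset\Omega$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limits}]
One of the four cases holds by Proposition \ref{p:dichotomy} and Theorem \ref{t:flat}. Cases (1) and (2) exclude each other, and so do (3) and (4). If $\Omega\ne\emptyset$, then (A) holds. In that case the flow is collapsed and its diameter is at least $c|t|$, which excludes (1) and (2).
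\end{proof}

\section{Construction of an approximate Killing field}\label{s:approx}

A family of short loops defines an isometry of each local cover that is close to the identity. We take a truncated logarithm of this isometry. For maps near the identity, such interpolating vector fields are a known tool in dynamics \cite{GV}.

Fix $k\ge1$, and choose $a_0,\dots,a_k$ so that $\sum_ja_jP(j)=P'(0)$ for all polynomials $P$ of degree at most $k$. Let $\{\sigma_y\}$ be a continuous, time-independent family of loops, with $\sigma_y$ based at $y$. Let $v_j(y,t)\in T_yM$ be the endpoint of the lift of the $j$-th iterate of $\sigma_y$ under $\exp_y^{g(t)}$. Define
\begin{equation}\label{e:Z}
Z=\sum_{j=1}^ka_jv_j.
\end{equation}

\begin{lem}\label{l:Z}
Let $\rho=\rho(x,t)$. Suppose the loops are defined on $B_t(x,\rho/2)$ and have length at most $\ell\le c_k\rho$. Then $Z$ is smooth near $(x,t)$. At $(x,t)$ we have $|Z|\ge\frac12|v_1|$ and $\rho^m|\nabla^mv_j|\le C_{k,m}\ell$, and
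\[
\rho^m|\nabla^m\LL_Zg|+\rho^{m+1}|\nabla^m\partial_tZ|\le C_{k,m}(\ell/\rho)^{k+1}.
\]
\end{lem}

\begin{proof}
Rescale so that $\rho=1$, and pull the flow back by $\exp_x^{g(t)}$ to $B(0,\frac12)\subset T_xM$. By \eqref{e:shi}, the metric coefficients and all their space-time derivatives are bounded on $[t-1,t]$. Below we shrink the ball when necessary.

Let $\gamma(y)$ be the endpoint of the lift of $\sigma_{\exp_xy}$ starting at $y$. The map $\gamma$ is continuous and $\exp_x\circ\gamma=\exp_x$. So it is a local isometry at all times, and $|\gamma-\mathrm{id}|\le C\ell$. The transformation law of the Christoffel symbols gives
\[
|\partial^2(\gamma-\mathrm{id})|\le C\big(|\gamma-\mathrm{id}|+|\partial(\gamma-\mathrm{id})|\big).
\]
By interpolation and differentiation, $\|\gamma-\mathrm{id}\|_{C^m}\le C_m\ell$ for all $m$.

Set $u_0=\mathrm{id}$ and $u_{j+1}=u_j\circ\gamma-u_j$. By induction, $\|u_j\|_{C^m}\le C\ell^j$. Newton's interpolation polynomial
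\[
\phi_s=\sum_{j=0}^k\binom sju_j
\]
satisfies $\phi_j=\gamma^j$ for $j=0,\dots,k$, and $\|\partial_s^n\phi_s\|_{C^m}\le C\ell^n$ for $s\in[0,k]$.

Let $\Phi(s)$ be either $\phi_s^*g$ or the vector field $y\mapsto\exp_y^{-1}\phi_s(y)$. By the chain rule, $\partial_s^{k+1}\Phi=O(\ell^{k+1})$ in every space-time $C^m$-norm. So Taylor's formula gives
\[
\Phi'(0)=\sum_ja_j\Phi(j)+O(\ell^{k+1}).
\]
Let $Z'=\partial_s\phi_s|_{s=0}$, which is independent of time. The first choice of $\Phi$ gives $\LL_{Z'}g=O(\ell^{k+1})$, since $\Phi(j)=g$ and $\sum a_j=0$. The second gives $Z'=Z+O(\ell^{k+1})$. This proves the main estimate.

Finally, $v_j=\exp_y^{-1}\gamma^j(y)$ and $\partial\gamma=I+O(\ell)$. This gives the bounds on $v_j$, and also $v_j=jv_1+O(\ell|v_1|)$. As $\sum ja_j=1$, we get $|Z|\ge\frac12|v_1|$.
\end{proof}

\section{The evolution of the Lie derivative}\label{s:lie}

We recall some identities from \cite{Br2,Lai2}. For a vector field $X$ and $h=\LL_Xg$,
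\begin{equation}\label{e:div}
\Delta X+\Ric(X)=\operatorname{div}h-\tfrac12\nabla\operatorname{tr}h.
\end{equation}
If $X$ solves
\begin{equation}\label{e:X}
\partial_tX=\Delta X+\Ric(X),
\end{equation}
then $\Box|X|\le0$ and $\partial_th=\Delta_Lh$. With a source term $Q$ in \eqref{e:X}, we have $\Box|X|\le|Q|$.

Let $V=2|\Ric|^2/R$. Then $0<V\le R$, $\Box R=VR$ and $S=(R-V)R$. The Anderson--Chow inequality \cite{AC} states that $R\cdot\Rm(h,h)\le|\Ric|^2|h|^2$ in dimension 3. So every solution of $\partial_th=\Delta_Lh$ satisfies, in the weak sense,
\begin{equation}\label{e:AC}
\Box|h|\le V|h|.
\end{equation}

\begin{prop}[Liouville theorem]\label{p:liouville}
Let $h$ be a bounded ancient solution of $\partial_th=\Delta_Lh$. Suppose that for each $\epsilon>0$ there are $C_\epsilon$ and $t_\epsilon$ with
\begin{equation}\label{e:hyp}
|h|\le\epsilon\rho^{-3}+C_\epsilon S\quad\text{for }t\le t_\epsilon.
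\end{equation}
Then $h=0$.
\end{prop}

\begin{proof}
We show $h(p,0)=0$ for any $p$. Other times are treated in the same way. We estimate the two terms of \eqref{e:hyp} separately.

Fix $s<0$ and let $u(\cdot,t)=P^0_{s,t}(\rho^{-3})$. By Lemma \ref{l:heat}, $u\le C(1+t-s)^{-3/2}$. So $a(t)=\int_s^t\sup u$ is bounded independently of $s$. Since $V\le R$,
\[
\Box(u+aR)=R\sup u+aVR\ge V(u+aR).
\]
The maximum principle gives
\begin{equation}\label{e:first}
P^V_{s,0}(\rho^{-3})\le C\quad\text{for all }s<0.
\end{equation}

Next, since $P^V_{s,t}R=R$, the weight
\[
R(p,0)^{-1}\exp\Big(\int_{-T}^0V(\mathbf x_s,s)\,ds\Big)R(\mathbf x_{-T},-T)
\]
defines a probability measure on backward Brownian paths. Apply Jensen's inequality for this measure to $\int_{-T}^0(R-V)(\mathbf x_s,s)\,ds$. By the Markov property we obtain
\[
\frac1{R(p,0)}\int_{-T}^0P^V_{s,0}S(p)\,ds\le\log\frac{P^R_{-T,0}R(p)}{R(p,0)}.
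\]
For $U=R$, equation \eqref{e:adjoint} has no zeroth order term, so its kernel is uniformly bounded for $s\le-1$. By \eqref{e:mass}, $P^R_{-T,0}R(p)\le CT^3$. Hence for large $T$,
\begin{equation}\label{e:second}
\int_{-T}^0P^V_{s,0}S(p)\,ds\le C\log T.
\end{equation}

By \eqref{e:AC}, $|h|(p,0)\le P^V_{s,0}|h|(p)$ for every $s$. Average over $s\in[-T,-T/2]$ and use \eqref{e:hyp}, \eqref{e:first} and \eqref{e:second}. This gives
\[
|h|(p,0)\le C\epsilon+CC_\epsilon T^{-1}\log T.
\]
Let $T\to\infty$ and then $\epsilon\to0$.
\end{proof}

\section{Construction of a Killing field}\label{s:killing}

\subsection{Flows with a flat backward limit}

\begin{prop}\label{p:killingA}
Suppose (A) holds, and view $\gamma\in\Lambda$ as a parallel vector field on $(\Omega,g_{-\infty})$. Then $\gamma$ extends to a bounded, time-independent vector field $X$ on $M$ that is Killing for every $g(t)$. Its time-one map is the identity.
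\end{prop}

\begin{proof}
For $y\in\Omega$, let $\sigma_y$ be the $g_{-\infty}$-geodesic loop in the class $\gamma$. Since $g(t)\le g_{-\infty}$, it has length at most $\ell=|\gamma|$ at all times. Enlarge $D$ if necessary. By Theorem \ref{t:flat}(3), Lemma \ref{l:Z} applies with $k=10$ on $\{\rho>2D\}$.

The function $\rho$ is uniformly continuous in space-time on $\{\rho\le10D\}$, because the derivatives of $R$ are bounded. So there is a cutoff $\chi$ with bounded derivatives, equal to $0$ where $\rho\le3D$ and to $1$ where $\rho\ge6D$. By \eqref{e:div} and Lemma \ref{l:Z},
\[
Q=(\partial_t-\Delta-\Ric)(\chi Z)\quad\text{satisfies}\quad|\nabla^mQ|\le C_m\rho^{-10}.
\]
Solve \eqref{e:X} with initial value $\chi Z$ at time $-T$, and let $T\to\infty$. By Lemma \ref{l:heat} we obtain an ancient solution $X$ with
\begin{equation}\label{e:XZ}
|X-\chi Z|(x,t)\le C\int_0^\infty(\rho(x,t)+\tau)^{-5}\,d\tau\le C\rho(x,t)^{-4}.
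\end{equation}
Interior estimates give the same bound for the derivatives. So $X$ and its derivatives are bounded, and $h=\LL_Xg$ satisfies $|h|\le C\rho^{-4}$.

We now verify \eqref{e:hyp}. If it fails for some $\epsilon$, there are points $(x_i,t_i)$ with $t_i\to-\infty$ at which $|h|>\epsilon\rho^{-3}+iS$. At these points $\rho\le C/\epsilon$, so $|h|\ge c$, and $S\to0$. By Lemma \ref{l:inj}, the flows $(M,g(t_i+t),x_i)$ converge to a non-flat eternal flow $N$ on which $S$ has a zero. So $N$ is covered by $\R\times\cigar$.

The fields $X,Z,v_j$ converge, and we keep their names in the limit. On $\{\rho>2D\}$, the field $v_1$ defines geodesic loops of length at most $\ell$ that depend continuously on $(x,t)$. Where $\rho$ is large these loops avoid the axis.

The universal cover of the complement of the axis has the form $dr^2+\psi(r)^2d\phi^2+dz^2$, with $\phi,z\in\R$. The part of its space-time where $\rho$ is large is connected. So the loops determine a single deck transformation. This is an isometry with bounded displacement for large $r$, so it has the form
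\[
(r,\phi,z)\mapsto(r,\phi+a,z+b).
\]
The field $K=a\partial_\phi+b\partial_z$ is a bounded, time-independent Killing field on $\R\times\cigar$, and it solves \eqref{e:X}.

As $r\to\infty$ the cover becomes Euclidean, so $v_j-jK\to0$ and $Z-K\to0$. This is uniform in time by self-similarity. By \eqref{e:XZ}, for each $\eta>0$ we have $|X-K|\le\eta+C_\eta\rho^{-1}$ on $\R\times\cigar$. Since $\Box|X-K|\le0$, Lemma \ref{l:heat} gives $X=K$. So $h$ vanishes in the limit, a contradiction.

Proposition \ref{p:liouville} now gives $h=0$ on $M$, and \eqref{e:div} gives $\partial_tX=0$. For $x\in\Omega$ we have $v_j(x,t)\to j\gamma$ and $\rho(x,t)\to\infty$ as $t\to-\infty$. So $X=\gamma$ on $\Omega$ by \eqref{e:XZ}. The time-one map of $X$ is an isometry that fixes the open set $\Omega$ pointwise, so it is the identity.
\end{proof}

\subsection{Flows that collapse with bounded diameter}

\begin{prop}\label{p:killingB}
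If (B) holds, then the flow admits an effective isometric circle action.
\end{prop}

\begin{proof}
We first find a family of polynomially short essential loops. Apply (C2) to $g_i=T_i^{-1}g(-T_i)$ with a fixed small $\epsilon$. Here $n\in\{1,2\}$. By volume convergence and comparison for Alexandrov spaces \cite{BGP}, balls of radius $r\le1$ in $M/T^n$ have volume at least $cr^{3-n}$.

Give the Lie algebra of $T^n$ the norm $\|X\|=\max|X|_{g_i'}$. Killing fields satisfy $|\nabla^2X|\le C|X|$. So $\|X\|$ is uniformly comparable to $|X|+|\nabla X|$ at any one point. Choose a basis $X_1,\dots,X_n$ in which this norm is uniformly comparable to the Euclidean norm.

The invariant function $J=|X_1\wedge\dots\wedge X_n|$ is uniformly Lipschitz, and $\max J\ge c$. For $n=1$ this is clear. For $n=2$, if it failed, a limit on local covers would give linearly independent Killing fields with $X_2=fX_1$ on an open set. The Killing equation would then force $df=0$, a contradiction.

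Let $\mu$ be the covolume of the integral lattice in this basis. The coarea formula gives
\[
CT_i^{-\delta}\ge\vol(M,g_i')=\mu\int_{M/T^n}J\ge c\mu.
\]
By Minkowski's theorem there is a non-zero lattice vector of norm at most $CT_i^{-\delta/2}$. By Lemma \ref{l:orbit} its orbits are essential loops for $g_i'$, hence also for $g_i$.

Write $T=T_i$, and apply Lemma \ref{l:Z} to these loops at time $-T$ with $k$ large. Using Lemma \ref{l:inj}, we get a vector field $Z$ on $M$ with
\[
|Z|\ge\iota,\qquad|\LL_Zg|\le T^{-10}\qquad\text{for the metric }g(-T).
\]
Solve \eqref{e:X} with $X(-T)=Z$, and let $h=\LL_Xg$. The function $1+(t+T)R$ is a supersolution of $\Box u=Vu$. So $|h|\le CT^{-9}$ on $[-T,0]$. By \eqref{e:div} and interior estimates,
\[
|X(0)-Z|_{g(0)}\le C\int_{-T}^0\sup|\nabla h|\,dt\le CT^{-8}.
\]

Since $\vol(M,g(-T))\le T^{3/2}$, there is a point $x$ with $\exp\int_{-T}^0R(x,t)\,dt\le CT^{3/2}$. As $2\Ric\le Rg$, we have $|Z|_{g(0)}\ge cT^{-3/4}$ at $x$. Hence the normalized fields $\widehat X=X(0)/\max|X(0)|$ satisfy $\LL_{\widehat X}g(0)\to0$ in $C^1$. They are therefore bounded in $C^2$, and converge to a non-zero Killing field of $g(0)$.

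So the compact group of isometries of $g(0)$ contains a circle. By Kotschwar's backward uniqueness theorem \cite{Kot}, these are isometries of every $g(t)$.
\end{proof}

\section{Proof of the $O(2)$-symmetry}\label{s:O2}

In this section (A) holds and $\Lambda$ has rank one. Let $X$ be the Killing field that Proposition \ref{p:killingA} assigns to a generator. Let $\varphi=|X|$ and $\Gamma=\{X=0\}$. Since $X$ is bounded and $|\nabla^2X|\le CR|X|$, we have $|\nabla X|\le C\rho^{-1}$.

By Lemma \ref{l:inj}, a sufficiently short orbit has a center of mass. This is a fixed point, where $|\nabla X|\ge2\pi$. So there is $\delta_0>0$ such that
\begin{equation}\label{e:nearaxis}
\varphi\le\delta_0\quad\Longrightarrow\quad d_t(\cdot,\Gamma)\le\varphi,\quad|\nabla X|\ge1,\quad\rho\le C.
\end{equation}

\begin{lem}\label{l:axis}
The set $\Gamma$ is non-empty. For each $A$ there is $A'$ such that, for $t\ll0$, every point with $\rho\le A$ lies within distance $A'$ of $\Gamma$.
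\end{lem}

\begin{proof}
Suppose $t_i\to-\infty$, $\rho(y_i,t_i)\le A$ and $d_{t_i}(y_i,\Gamma)\to\infty$, where we allow $\Gamma=\emptyset$. The flows based at $(y_i,t_i)$ converge to a non-compact non-flat eternal flow $N$. By \eqref{e:nearaxis}, $N$ has a circle action without fixed points, so it is not diffeomorphic to $\R^3$. Hence $N$ is the quotient of $\R\times\cigar$ by a screw motion. The spheres about a point $z$ on its closed axis have bounded diameter.

If $\Gamma$ were empty, we could take the $y_i$ from Theorem \ref{t:flat}(2) and contradict Claim \ref{c:planar}. So $\Gamma\ne\emptyset$.

Let $z_i\to z$ and $r=d_{t_i}(z_i,\cdot)$. Choose $a$ much larger than $\sup\varphi$ and the length of the closed axis. Set $W_1=\{r<4a\}$ and $W_2=\{r>a\}$. A cigar circle of radius $2a$ is contractible in $W_1$. Next take the point with $r=2a$ on a minimizing geodesic from $z_i$ to $\Gamma$. Sliding its orbit along the geodesic to $\Gamma$ contracts that orbit in $W_2$.

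For large $\lambda$ and $i$, both loops are essential at time $t_i-\lambda$; for the orbit this follows from Lemma \ref{l:orbit}. As in Step 1 of Proposition \ref{p:dichotomy}, we obtain an $\epsilon_0$-toric triple. By Lemma \ref{l:toric}, a blow-down at a point of $\Omega$ is a line. But by Theorem \ref{t:flat} and \eqref{e:close} it is $\R^2$, a contradiction.
\end{proof}

\begin{prop}\label{p:twist}
The distribution orthogonal to $X$ is integrable and independent of time.
\end{prop}

\begin{proof}
\textbf{Step 1: The equation of the twist.}
Write $\nabla_vX=\xi\times v$ and $\omega=\langle X,\xi\rangle$. On $M\setminus\Gamma$ let
\[
u=\log\varphi,\qquad e=X/\varphi,\qquad\beta=|\omega|\varphi^{-2},\qquad\vartheta=\varphi^{-2}X^\flat.
\]
The Killing and Ricci flow equations give
\begin{gather*}
\nabla\omega=X\times\Ric(X),\qquad\beta^2+|\nabla u|^2=|\xi|^2\varphi^{-2},\qquad\vartheta\wedge d\vartheta=2\omega\varphi^{-4}dv,\\
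\partial_tu=-\Ric(e,e),\qquad\Delta u=2\beta^2-\Ric(e,e),\qquad\partial_t\vartheta=-2\varphi^{-2}(\Ric(X)^\perp)^\flat.
\end{gather*}
So it suffices to show $\omega\equiv0$.

Both $\partial_t\vartheta$ and $d\vartheta$ annihilate $X$, so $\partial_t(\vartheta\wedge d\vartheta)=-d(\vartheta\wedge\partial_t\vartheta)$. This is the conservation law
\[
\partial_t(\omega\varphi^{-4}dv)=\operatorname{div}(\varphi^{-4}\nabla\omega)\,dv.
\]
With $U=R-4\Ric(e,e)+4\beta^2-4|\nabla u|^2$, these identities give
\[
\Box\beta\le U\beta,\qquad(-\partial_t-\Delta+R-U)\varphi^{-2}=0.
\]

Where $\varphi\le\delta_0$, integrate $|\nabla\omega|\le\varphi^2$ from $\Gamma$ and use \eqref{e:nearaxis}. This gives $\beta\le C\varphi$ and $U\le C-c\varphi^{-2}$ there. Hence everywhere
\begin{equation}\label{e:betaU}
\beta\le C\rho^{-1},\qquad U\le C\rho^{-2}.
\end{equation}
Fix $\delta>0$ with $U\le-1$ on $\{\varphi\le\delta\}$. Let $U_0=\max\{U,-C_1\}$, where $C_1\ge1$ is so large that $U_0=U$ on $\{\varphi\ge\delta\}$. Then $U_0$ is bounded. Extended by zero to $\Gamma$, the function $\beta$ is a weak subsolution of $\Box\beta=U_0\beta$ on $M$. The function $w_0=\min\{\varphi^{-2},\delta^{-2}\}$ lies between two positive constants, and weakly
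\begin{equation}\label{e:w0}
(-\partial_t-\Delta+R-U_0)w_0\ge w_0\mathbf 1_{\{\varphi<\delta\}}.
\end{equation}

\smallskip\noindent
\textbf{Step 2: Loss of mass near the axis.}
Fix $p\in M$, $a>0$ and $D_1>0$, and let $\Theta=\{\rho\le D_1\}$. We claim that for some $\eta>0$, the potential $U_\eta=U_0+\eta\mathbf 1_\Theta$ satisfies
\begin{equation}\label{e:eta}
P^{U_\eta}_{-T,0}1(p)\le CT^3e^{\eta aT/2}.
\end{equation}
For $t\ll0$ and $\eta\in[0,1]$, let $w^\eta$ solve \eqref{e:adjoint} with potential $U_\eta$ on $[t-1,t]$, with $w^\eta=w_0$ at time $t$. Then $w^0\le w_0$ and $w^\eta\le e^\eta w^0$. The flow has bounded geometry, so two-sided Gaussian bounds hold on unit time intervals.

By Duhamel's formula and the upper bound, there is $A$, independent of $\eta$ and $t$, such that
\[
w^\eta(y,t-1)\le(1+\eta a/2)\,w_0(y,t-1)
\]
whenever $B_{t-1}(y,A)\times[t-1,t]$ misses $\Theta$. By Lemma \ref{l:axis}, every other point $y$ is within bounded distance of a ball of fixed radius on which $\varphi<\delta$. For these points, \eqref{e:w0} and the lower bound give $w^0(y,t-1)\le e^{-\eta_0}w_0(y,t-1)$ with a uniform $\eta_0\in(0,1]$.

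Taking $\eta=\eta_0$, we get $w^\eta\le e^{\eta a/2}w_0$ everywhere at time $t-1$. By iteration, the kernel of $P^{U_\eta}_{-T,0}$ at $p$ is at most $Ce^{\eta aT/2}$. So \eqref{e:mass} gives \eqref{e:eta}.

\smallskip\noindent
\textbf{Step 3: The twist vanishes.}
Recall that $\mathcal B_t=B_t(x_0,\varrho/2)$, and let
\[
\mu(T)=P^{U_0}_{-T,0}1(p),\qquad m(T)=P^{U_0}_{-T,0}\mathbf 1_{M\setminus\mathcal B_{-T}}(p).
\]
The reduced distance from $(p,0)$ is bounded at $x_0$, and $\varrho(-T)\ge cT$. So \eqref{e:l} and Lemma \ref{l:heat} give $\nu_{p,0;-T}(M\setminus\mathcal B_{-T})\le Ce^{-c_0T}$ for some $c_0>0$.

In the Feynman--Kac formula for $m(T)$, split the paths according to whether they spend time at least $aT$ in $\Theta$. Use \eqref{e:eta} for those that do, and \eqref{e:betaU} for the others. This gives
\[
m(T)\le CT^3e^{-\eta aT/2}+C\exp\big((C_2a+C_2D_1^{-2}-c_0)T\big),
\]
where $C_2$ and $c_0$ do not depend on $a$ or $D_1$. Choosing $a$ small and $D_1$ large, we see that $m(T)$ decays exponentially.

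On $\mathcal B_{-T}$ we have $\rho\ge cT$. So \eqref{e:betaU} gives
\[
\mu'(T)=P^{U_0}_{-T,0}U_0(p)\le CT^{-2}\mu(T)+Cm(T),
\]
and $\mu$ is bounded. Finally,
\[
\beta(p,0)\le P^{U_0}_{-T,0}\beta(p)\le CT^{-1}\mu(T)+Cm(T)\to0.
\]
The same argument applies at every time, so $\omega\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inherit}]
In case (4), Proposition \ref{p:killingA} gives two periodic Killing fields. They commute on $\Omega$, hence on $M$, and they generate an effective $T^2$-action. There is no such action on $\R^3$, so $M=S^3$.

In case (3), $X$ generates an effective circle action, which has fixed points by Lemma \ref{l:axis}. Such an action on $S^3$ or $\R^3$ is equivalent to the standard rotation \cite{Ray}. So $M\setminus\Gamma$ is a principal circle bundle over an open disk $N$. By Proposition \ref{p:twist}, its connection $\vartheta$ is flat and independent of time. Hence $\vartheta=d\theta$ in a suitable trivialization, and
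\[
g(t)=g_N(t)+\varphi^2d\theta^2.
\]
The reflection $\theta\mapsto-\theta$ preserves distances on the dense set $M\setminus\Gamma$, so it extends to an isometry of $M$. Thus the flow is $O(2)$-symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
As explained in Section \ref{s:pre}, we may assume that the curvature is positive. We go through the cases of Theorem \ref{t:limits}. In case (1) the flow is rotationally symmetric \cite{Br2,BDS}. In case (2), condition (A) fails, so (B) holds and Proposition \ref{p:killingB} applies. Cases (3) and (4) are covered by Theorem \ref{t:inherit}. If $M$ is non-compact, only (1) and (3) can occur, and in both the flow is $O(2)$-symmetric.
\end{proof}

\end{document}
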